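\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathbf A}
\newcommand{\bd}{\mathbf d}
\newcommand{\YM}{\mathrm{YM}}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\sS}{\mathscr S}
\newcommand{\sB}{\mathscr B}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\title{{\sc Convergence of Yang--Mills connections on cylindrical ends and necks}}
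\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Yang--Mills connection of finite energy on a cylindrical end converges to a single flat connection. On stretching cylinders we show that the necks converge to geodesics in the stratified moduli space of flat connections, and we compute their energy and length. Neither self-duality nor any non-degeneracy is assumed. The method also gives a version of Simon's uniqueness theorem for analytic elliptic equations without a damping term.
\end{abstract}

\maketitle

\section{Introduction}

A connection $\bA$ on a principal bundle over a Riemannian manifold is called Yang--Mills if it is a critical point of $\int|F_\bA|^2$. We consider smooth Yang--Mills connections on product cylinders $I\times Y$. Here $Y$ is a closed Riemannian manifold of any dimension, and the bundle is pulled back from a fixed bundle over $Y$ with compact structure group $G\subset O(r)$.

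If we write $\bA=A(t)+\phi(t)\,dt$, the curvature has the components $E=\dot A-d_A\phi$ and $B=F_A$, and the Yang--Mills equations read
\begin{equation}\label{eq:YM}
\dot E+[\phi,E]=d_A^*B,\qquad d_A^*E=0.
\end{equation}
With $\norm\cdot$ the norm of $L^2(Y)$ we set
$$N(t)^2=\norm{E(t)}^2+\norm{B(t)}^2,\qquad \YM(\bA,I)=\int_IN^2\,dt,\qquad H=\norm{E(t)}^2-\norm{B(t)}^2.$$
By \eqref{eq:YM} and the Bianchi identity, $H$ does not depend on $t$. We measure distances between gauge classes on $Y$ by $\bd([A],[A'])=\inf_g\norm{g^*A-A'}$ and write $\M$ for the moduli space of flat connections.

Where the energy is small, the curve $[A(t)]$ stays near $\M$. Two basic questions are whether this curve converges if the cylinder is infinite and the energy finite, and what it looks like on a sequence of longer and longer cylinders, as they arise when a manifold is stretched along a hypersurface.

For \emph{anti-self-dual} connections in dimension four, $A(t)$ is a gradient line of the Chern--Simons functional. Morgan, Mrowka and Ruberman \cite{MMR} used the \L ojasiewicz--Simon inequality \cite{Simon} to prove convergence for every $Y$ in this case, see also Taubes \cite{Taubes}. Near a \emph{non-degenerate} flat connection one can instead use the linearised equation to obtain exponential decay, compare \cite{Donaldson} and, for the full Yang--Mills equations and $Y=S^3$, \cite{Uh-rem,Rade}. To our knowledge both questions have remained open for the full equations over a general $Y$, for which $\M$ can be singular and non-reduced. Simon's theorem does treat second order equations, but it needs a first order damping term, as does the result \cite{BMPS} for scalar equations on a strip, and \eqref{eq:YM} has no such term. For recent work on the related problem of Ricci-flat cylindrical ends we refer to \cite{YZ}.

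Our first result answers the first question.

\begin{thm}\label{thm:end}
Let $\bA$ be a Yang--Mills connection of finite energy on $[0,\infty)\times Y$, written in temporal gauge $\phi=0$. Then there are a flat connection $\Gamma$ on $Y$ and a number $\nu>0$ such that, for all $j$ and all $t\ge1$,
$$\norm{A(t)-\Gamma}_{C^j(Y)}\le C_jt^{-\nu}\qquad\text{and}\qquad \YM(\bA,[t,\infty))\le Ct^{-1-2\nu}.$$
\end{thm}

In general the rate is no better than polynomial, as the solution $A=t^{-1}\sum e_j\,dy^j$ over $T^3$ shows, where $e_j\in\mathfrak{su}(2)$ satisfy $[e_1,e_2]=e_3$ and its cyclic permutations.

The model for the second question is the theory of harmonic maps from degenerating surfaces. There the energy lost on a neck is determined by the Hopf differential \cite{Zhu}, and necks converge to geodesics of the target \cite{CT,CLW}. Rupflin \cite{Rupflin} extended the latter result to almost harmonic maps under a sharp condition on the tension, and Song \cite{Song} studied necks of Yang--Mills--Higgs fields over surfaces. For harmonic maps the curve moves near a smooth, normally non-degenerate critical manifold, namely the constant loops. Since $\M$ need not have this property, we have to say what we mean by a geodesic.

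The space $\M$ is covered by finitely many Kuranishi charts. In each of them it is the quotient by a compact group of an analytic subset $Z$ of a finite dimensional ball, and the $L^2$ metric induces a Riemannian metric $\mathsf g$ on this ball. In Section \ref{sect:proof} we fix such an atlas and a stratification of each $Z$ into finitely many smooth manifolds, independently of any solution. We call a curve in $\M$ a \emph{stratified geodesic} if it is parametrised by arclength with respect to $\bd$ and if, on every compact interval on which it stays in a chart, it lifts to a curve in $Z$ of unit speed that solves the geodesic equation of a stratum for as long as it remains in that stratum. The geodesic equation then holds on an open and dense set of times. In the Morse--Bott case $Z$ is the whole ball, there is only one stratum, and the lift is an ordinary geodesic.

\begin{thm}\label{thm:neck}
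Let $\bA_i$ be Yang--Mills connections with uniformly bounded energy on $[-T_i,T_i]\times Y$, where $T_i\to\infty$. After passing to a subsequence there are times
$$-T_i=t_i^0<t_i^1<\dots<t_i^{\bar m}=T_i$$
such that the following holds for each $m\in\{1,\dots,\bar m\}$. We have $\ell_i:=t_i^m-t_i^{m-1}\to\infty$, the limits
$$\Gamma^-=\lim_{R\to\infty}\lim_{i\to\infty}[A_i(t_i^{m-1}+R)],\qquad \Gamma^+=\lim_{R\to\infty}\lim_{i\to\infty}[A_i(t_i^{m}-R)]$$
exist and lie in $\M$, and the energy on the necks $I_i(R)=[t_i^{m-1}+R,t_i^m-R]$ satisfies
\begin{equation}\label{eq:energy-id}
\lim_{R\to\infty}\limsup_{i\to\infty}\big|\YM(\bA_i,I_i(R))-H_i\ell_i\big|=0.
\end{equation}
Moreover the limit $L=\lim_i\ell_i\sqrt{H_i^+}\in[0,\infty]$ exists, where $H^+=\max(H,0)$, and we have:
\begin{enumerate}
\item If $L=0$, then $\Gamma^-=\Gamma^+$, and the length of the curves $[A_i]|_{I_i(R)}$ tends to zero as $i\to\infty$ and then $R\to\infty$.
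\item If $0<L<\infty$, then the curves $\gamma_i(s)=[A_i(t_i^{m-1}+H_i^{-1/2}s)]$ converge locally uniformly on $(0,L)$ to a stratified geodesic of length $L$ from $\Gamma^-$ to $\Gamma^+$.
\item If $L=\infty$, then the curves $\gamma_i(s)$ and $[A_i(t_i^m-H_i^{-1/2}s)]$ converge locally uniformly on $(0,\infty)$ to stratified geodesics of infinite length that start at $\Gamma^-$ and $\Gamma^+$.
\end{enumerate}
\end{thm}

All three cases occur, and energy can be lost, already for the abelian connections $A_i=c_it\,\omega$ given by a harmonic one-form $\omega$. The regions at bounded distance from the times $t_i^m$ are described by the usual compactness theory; in dimension four their energy is accounted for by a limit connection and finitely many bubbles \cite{Uh-cpt,Uh-rem,Riviere}. Since a curve parametrised by arclength is not constant, and since $L=0$ implies $H_i^+\ell_i\to0$, we obtain

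\begin{cor}
If $\M$ is a finite set, then $\Gamma^-=\Gamma^+$ on every neck and no energy is lost on the necks, however degenerate the flat connections are.
\end{cor}

Our argument also gives the following undamped version of Simon's theorem. It applies for example to harmonic maps, to minimal graphs and to semilinear elliptic gradient systems.

\begin{thm}\label{thm:general}
Let $Y$ and $M$ be real analytic Riemannian manifolds, with $Y$ closed. For maps $u:[0,\infty)\times Y\to M$ consider a functional $\iint F(\cdot,u,\nabla u,\dot u)\,dv_Y\,dt$ whose integrand is real analytic, independent of $t$, even in $\dot u$, and satisfies the strict Legendre--Hadamard condition. Let $u$ be a smooth critical point with relatively compact image and bounded derivatives of every order. If $\norm{\dot u(t)}\to0$ as $t\to\infty$, then $u(t)$ converges smoothly, at a polynomial rate, to a critical point that does not depend on $t$.
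\end{thm}

For the necks we follow the scheme used for almost harmonic maps in \cite{Rupflin}. We bound the speed of the curve from below, here by $\sqrt H$, and split the neck into one connected region on which this bound governs the motion and a remainder of negligible length. The main difficulty is that the exponential decay estimates available for harmonic maps have no counterpart here. The potential $\norm B^2$ reduces to an analytic function $f$ in finitely many variables whose singularities are arbitrary, and we have to exclude that the curve is trapped in narrow channels of $f$.

We do this with a virial identity. It needs a small Lipschitz vector field that increases $f$ at a definite logarithmic rate and almost never decreases distances. Expanding vector fields of a similar kind go back to Palamodov's work on instability in mechanics, see \cite{Palamodov} and, for logarithmic vector fields, \cite{BP}. In general they cannot be chosen $C^1$ \cite[Proposition A.1]{Yuan}. That stability problem is also the subject of the recent preprints \cite{Yuan,LD}. We use no result from these papers and construct the fields we need in Section \ref{sect:fields}. In Section \ref{sect:est} we use them to estimate connections on low energy regions. Theorems \ref{thm:end} and \ref{thm:neck} are proved in Section \ref{sect:proof}, and Section \ref{sect:general} contains the changes needed for Theorem \ref{thm:general}.

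\section{Almost monotone vector fields for analytic functions}\label{sect:fields}

We write $D_R\subset\R^n$ for the open ball of radius $R$ about $0$, and $vg$ for the derivative of a function $g$ in the direction $v$. A vector field $U$ is called $\eps$-monotone if $\ip{U(x)-U(x')}{x-x'}\ge-\eps|x-x'|^2$ for all $x,x'$. The goal of this section is the following result.

\begin{prop}\label{prop:fields}
Let $f$ be real analytic near $\overline D_R$ with $f(0)=0$. There are $\La\ge1$ and $\theta\in(0,\frac12]$ such that, for every $\eps>0$ and all sufficiently small $\mu>0$, there exist $\La$-Lipschitz vector fields $U$ on $D_R$ and $V$ on $D_{2\mu}$ with the following properties.
\begin{enumerate}
\item[(a)] $U$ is $\eps$-monotone and $|U|\le\mu^\theta$. Wherever $|f|\le\mu$ we have $Uf=\kappa f$ for some $\kappa=\kappa(x)\in[\frac12,\La]$.
\item[(b)] $V-\mathrm{id}$ is $\eps$-monotone, $|V(x)-x|\le\eps\mu$, and $Vf=\kappa f$ for some $\kappa=\kappa(x)\ge0$.
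\end{enumerate}
\end{prop}

We build these fields one stratum at a time, as in the theory of Lipschitz stratifications of Mostowski \cite{Mostowski} and Parusi\'nski \cite{Par}, taking care that monotonicity is almost preserved at each step.

In this section \emph{definable} means globally subanalytic. We use the standard facts collected in \cite{DM}: definability is preserved by first order formulas, there are analytic cell decompositions, $\dim(\overline X\setminus X)<\dim X$, and definable functions of one variable have Puiseux expansions. We also need the preparation theorem.

\begin{thm}[\cite{Par,LR}, see also \cite{CM}]\label{thm:prep}
Given finitely many definable sets in $\R^{m+1}$ and definable functions $g$ on $\R^{m+1}$, there is a finite partition into analytic cells, compatible with the sets, on which the functions are analytic and for which the following holds. Each cell is either a graph over a cell $\mathcal C\subset\R^m$ or open in $\mathcal C\times\R$. In the second case there is a definable analytic `centre' $\zeta$ on $\mathcal C$ such that $t=|y-\zeta(p)|>0$ at all points $(p,y)$ of the cell, and each $g$ is on this cell either zero or of the form
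$$g=M_0\,W(M_1,\dots,M_l),\qquad M_j=a_j(p)\,t^{r_j}.$$
Here $r_j\in\mathbb Q$, the $a_j$ are definable, analytic and nowhere zero, the map $(M_1,\dots,M_l)$ is bounded, and $W$ is analytic and positive near the closure of its image.
\end{thm}

We call a pair $(a,\la)\in(0,\infty)\times\R$ \emph{$\eps$-balanced} if
$$a\le\eps^{-1}\ \Rightarrow\ \la\ge-\eps\qquad\text{and}\qquad a\ge\eps\ \Rightarrow\ \la\le\eps.$$
The example to keep in mind is $(\mu^\la,\la)$ for small $\mu$.

A \emph{system} $\sS$ on $\R^m$ is a finite partition of $\R^m$ into definable analytic submanifolds, called pieces, together with finitely many definable functions that are analytic and of constant sign ($-$, $0$ or $+$) on each piece. By cell decomposition we can refine a system so that it contains any given definable functions and is compatible with any given definable sets. Partially defined functions are extended by a constant.

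A vector $v$ at $p$ is \emph{$(\eps,\La)$-admissible} for $\sS$ if it is tangent to the piece through $p$ and if, for each function $g$ of $\sS$ with $g(p)\neq0$, the pair $(|g(p)|,v\log|g|)$ is $\eps$-balanced and $|v\log|g||\le\La$. If $g(p)=0$, tangency gives $vg=0$. The admissible vectors at a point form a convex set, and a vector that is admissible for a refinement of $\sS$ is admissible for $\sS$.

In the following $O(1)$ denotes a bound that depends only on $\La$ and the definable data, while $o(1)$ may also depend on $\eps$ and tends to zero with $\eps$. We write $a\asymp a'$ if $a/a'$ and $a'/a$ are $O(1)$. If $(a,\la)$ is $o(1)$-balanced and $\la=O(1)$, then the definition gives
\begin{align}
&(a',r\la+o(1))\text{ is $o(1)$-balanced if $r$ is fixed and }a'\asymp a^r,\label{rule1}\\
&a\la=o(1)\text{ if }a=O(1).\label{rule2}
\end{align}
In particular, bounded functions of $\sS$ have derivative $o(1)$ in admissible directions.

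Given a finite set $\sB$ of positive functions of a system and an $(\eps,\La)$-admissible vector $v$ at $p$, we set $\la_b=v\log b$ and $\tau=|\log\eps|^{-1/2}$, and define
\begin{equation}\label{def:beta}
\beta(s)=\max\Big\{-\La,\ \max_{b\in\sB}\Big(\la_b-\tau\log^+\frac s{b(p)}\Big)\Big\}\in[-\La,\La],\qquad s\ge0.
\end{equation}
This will be the rate at which we expand at distance $s$ from $p$.

\begin{lemma}\label{lemma:lift}
Let $\sS$ be a system on $\R^{m+1}$. There are a system $\sS'$ on $\R^m$ and a set $\sB\ni1$ of positive functions of $\sS'$ such that the following holds whenever $v$ is $(\eps,\La)$-admissible for $\sS'$ at $p$.
\begin{enumerate}
\item[(a)] For every $y\in\R$ some vector $(v,\dot y)$ is $(o(1),O(1))$-admissible for $\sS$ at $(p,y)$.
\item[(b)] For every $s_0>0$ there is $s\in[s_0,2s_0]$ such that $(v,\beta(s_0)s)$ is $(o(1),O(1))$-admissible for $\sS$ at $(p,s)$.
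\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:prep} to the pieces and functions of $\sS$, and write each monomial $M_j$ with $r_j\ne0$ as $\pm(t/b)^{r_j}$. Let $\sB$ consist of $1$, of these functions $b$ and of the functions $|\zeta|$, all set equal to $1$ where they are undefined or zero. Let $\sS'$ be compatible with the base cells and contain the quotients of elements of $\sB$, the centres, the monomials with $r_j=0$ and, for each graph cell $y=\xi(p)$, the functions $g(p,\xi(p))$.

We first show that, for all $s>0$ and $b\in\sB$,
\begin{equation}\label{eq:fit}
(s/b,\ \beta(s)-\la_b)\text{ is $\sqrt\tau$-balanced}
\end{equation}
once $\eps$ is small. If $s/b\le\tau^{-1/2}$, then $\beta(s)-\la_b\ge-\tau\log\tau^{-1/2}\ge-\sqrt\tau$. Suppose that $s/b\ge\sqrt\tau$ and let $b'\in\sB$. If $b'/b\ge\eps$, then $\la_{b'}\le\la_b+\eps$ by admissibility. Otherwise $s/b'\ge\sqrt\tau/\eps$. As $\tau\log(\sqrt\tau/\eps)\to\infty$, the term of $b'$ in \eqref{def:beta} is then at most $-\La\le\la_b$. Hence $\beta(s)\le\la_b+\eps$, which proves \eqref{eq:fit}.

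Next let $(p,y)$ lie in a cell that is not a graph. Every vector $w=(v,\dot y)$ is tangent to this cell. We claim that $w$ is $(o(1),O(1))$-admissible provided $\beta'=w\log t$ satisfies
\begin{equation}\label{eq:crit}
\beta'=O(1)\quad\text{and}\quad(t/b,\ \beta'-\la_b)\text{ is $o(1)$-balanced for all }b\in\sB.
\end{equation}
Indeed, all pairs $(|M_j|,w\log|M_j|)$ are then $o(1)$-balanced by \eqref{rule1}. By \eqref{rule2} we get $wM_j=o(1)$ for $j\ge1$. Thus $W\asymp1$ and $w\log W=o(1)$, and \eqref{rule1} gives the claim.

To prove (a) on such a cell we choose $\dot y$ so that $\beta'=\beta(t)$ and use \eqref{eq:fit}. On a graph cell we take $\dot y=v\xi$.

For (b) choose $s\in[s_0,2s_0]$ so that $(p,s)$ lies in no graph cell and $|s-\zeta(p)|\ge cs_0$ for all centres, where $c>0$ depends only on the number of cells. Put $\beta=\beta(s_0)$ and let $\zeta$ be the centre of the cell through $(p,s)$. If $\zeta(p)=0$, then $t=s$ and $\beta'=\beta$, so \eqref{eq:crit} holds. Otherwise $t\asymp\max(s,|\zeta|)$ and
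$$\beta'=\beta+(\beta-\la_{|\zeta|})\frac{\zeta}{s-\zeta}=\la_{|\zeta|}+(\beta-\la_{|\zeta|})\frac{s}{s-\zeta}.$$
If $|\zeta|\le s$, then $t\asymp s_0$, and the first expression gives $\beta'=\beta+o(1)$ by \eqref{eq:fit} and \eqref{rule2}. So \eqref{eq:crit} follows from \eqref{eq:fit}. If $|\zeta|>s$, then $t\asymp|\zeta|$, and the second expression gives $\beta'=\la_{|\zeta|}+o(1)$. Now \eqref{eq:crit} follows because the quotients $|\zeta|/b$ belong to $\sS'$.
\end{proof}

From now on we work on $\R\times\R^n$ with coordinates $(\mu,x)$. For $v\in\R^n$ we write $\hat v=(\mu,v)$, that is $\hat v=\mu\partial_\mu+v\cdot\nabla_x$. The fibre of a set $X$ over $\mu$ is denoted by $X_\mu\subset\R^n$.

\begin{lemma}\label{lemma:transport}
Let $\sS$ be a system on $\R^{1+n}$. There are a refinement $\sS^*$ of $\sS$ and a set $\sB\ni1$ of positive functions of $\sS^*$ with the following property. If $\hat v$ is $(\eps,\La)$-admissible for $\sS^*$ at $(\mu,p)$, then for every $q\in\R^n$ there is a vector
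$$w=v+\beta(|q-p|)\,(q-p)+o(1)|q-p|$$
such that $\hat w$ is $(o(1),O(1))$-admissible for $\sS$ at $(\mu,q)$. Here $\beta$ is defined by \eqref{def:beta} using $\hat v$.
\end{lemma}

\begin{proof}
Consider the map $(\mu,p,s,\omega)\mapsto(\mu,p+s\omega)$ on $\R^{1+n}\times\R\times\R^n$. Choose a system on its domain whose pieces are mapped into pieces of $\sS$ and which contains the components of $\omega$ and the pull-backs of the functions of $\sS$. Applying Lemma \ref{lemma:lift} $n+1$ times we eliminate first $\omega$ and then $s$. The last application gives $\sB$ and, after a further refinement, $\sS^*$.

For $q=p$ take $w=v$. Otherwise part (b) of Lemma \ref{lemma:lift}, with $s_0=|q-p|$, gives a number $s$. Part (a) then gives an admissible vector $(\hat v,\beta(s_0)s,\dot\omega)$ at the point with $\omega=(q-p)/s$. Since $|\omega|\le1$ we have $\dot\omega=o(1)$. The image of this vector is $\hat w$ with $w=v+\beta(s_0)s\omega+s\dot\omega$.
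\end{proof}

We can now choose admissible vectors coherently at all points.

\begin{lemma}\label{lemma:main}
Let $X\subset\R^{1+n}$ be definable, let $\sS$ be a system on $\R^{1+n}$ and let $R>0$. There are $\La$, $\theta>0$ and a function $\eps=\eps(\mu)\to0$ such that for all small $\mu>0$ there is a $\La$-Lipschitz, $\eps$-monotone vector field $U$ on $D_R$ with $|U|\le\eps\mu^\theta$ and the following property. For each $q\in D_R$ there is a vector $w$ for which $\hat w$ is $(\eps,\La)$-admissible at $(\mu,q)$ and
\begin{equation}\label{eq:approx}
|w-U(q)|\le\eps\min\big(\dist(q,X_\mu),\mu^\theta\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the case $X=\emptyset$.} We may assume that the coordinates $x_j$ belong to $\sS$. By Puiseux's theorem, $\mu\partial_\mu$ is $(o(1),O(1))$-admissible as $\mu\to0$ for any given system on $\R$. So by Lemma \ref{lemma:lift}(a) there is $\La$ such that
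$$\eps_0(\mu)=\inf\{\eps:\text{for every $q$ there is an $(\eps,\La)$-admissible $\hat w$ at }(\mu,q)\}$$
tends to zero with $\mu$. As $\eps_0$ is definable, $\eps_0(\mu)<\mu^{2\theta}$ for some $\theta>0$ and all small $\mu$. A $(\mu^{2\theta},\La)$-admissible vector $\hat w$ at a point with $|q|<R$ satisfies $|w_j|\le(\La+R)\mu^{2\theta}$. Hence we can take $U=0$.

\emph{Step 2: set-up of the induction.} By a \emph{$d$-sheet} we mean a set which, after a permutation of the $x_j$, has the form
$$S=\{(\mu,\Psi(\mu,z)):(\mu,z)\in\Omega\},\qquad\Psi(\mu,z)=(z,\xi(\mu,z)),$$
where $\Omega\subset\R^{1+d}$ is open and definable and $\xi$ is definable and analytic with $D_z\xi$ bounded. For small $\mu>0$ a definable set of dimension $d+1$ is a union of finitely many $d$-sheets and a set of dimension at most $d$. To see this, note that $\mu$ has only finitely many critical values on its regular part. Split the regular part according to which $d\times d$ minor of an orthonormal frame of the fibre is largest, and apply cell decomposition with $\mu$ and the corresponding coordinates placed first.

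Sets of dimension zero are covered by Step 1. By induction on $d$ and on the number of $d$-sheets it therefore suffices to treat $X=X'\cup S$, where $S$ is a $d$-sheet and the lemma is known, for all systems and radii, for every set $X'\cup X''$ with $\dim X''\le d$.

Take $\sS^*$ and $\sB$ from Lemma \ref{lemma:transport}. Let $\Pi$ be the orthogonal projection onto the tangent spaces of $S_\mu$, let $\nabla^S$ be the gradient along $S_\mu$, and put $G_b=\nabla^S\log b$ where this is defined. Refine $\sS^*$ so that it is compatible with $S$ and contains the components of $\Pi$ and of the $G_b$, $b\in\sB$.

For each $j\le d$ apply Theorem \ref{thm:prep}, with last variable $z_j$, to $\Omega$ and the functions $g(\mu,\Psi(\mu,z))$, $g\in\sS^*$. Let $\Sigma$ be the union of the boundaries of all open cells in $\Omega$ obtained in this way. On such a cell the prepared form gives
$$|\partial_{z_j}g|\le C|g|/|z_j-\zeta|\le C|g|/\dist(z,\Sigma_\mu).$$
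Let $X''$ be the union of $\overline S\setminus S$, of the part of $S$ over $\Sigma$, and of the pieces of $\sS^*$ in $S$ that are not open in $S$. Then $\dim X''\le d$. Lifting a shortest segment from $z$ to $\Sigma_\mu$ to the graph, we see that
\begin{equation}\label{eq:dist-Sigma}
\dist(\Psi(\mu,z),X''_\mu)\le C\dist(z,\Sigma_\mu)\le C\dist(z,\partial\Omega_\mu).
\end{equation}

Let $U$, $\La$, $\theta$ and $\eps$ be given by the lemma for $X'\cup X''$, $\sS^*$ and $R+1$. We fix a small $\mu$ and put
$$\rho(x)=\min\big(\dist(x,X'_\mu\cup X''_\mu),\mu^\theta\big),\qquad s(x)=\dist(x,S_\mu).$$
On $S_\mu\cap\{\rho>0\}$ we then have
\begin{equation}\label{eq:grad}
|\nabla^Sg|\le C|g|/\rho\quad\text{for all }g\in\sS^*,\qquad\text{and so}\qquad|\nabla^S\Pi|+|G_b|\le C/\rho.
\end{equation}
By \eqref{eq:dist-Sigma} and \eqref{eq:grad}, the part of $S_\mu$ within distance $c\rho(p)$ of such a point $p$ lies in a single graph over a ball, with curvature at most $C/\rho(p)$. Hence the nearest point projection $\pi$ to $S_\mu$ is well defined and smooth on
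$$\mathcal T=\{x\in D_R:s(x)<2\eps^{1/4}\rho(x)\},$$
and there $\rho\circ\pi\asymp\rho$ and $D\pi=\Pi\circ\pi+o(1)$.

\emph{Step 3: a field along the sheet.} Let $p\in S_\mu\cap D_{R+1}$ with $\rho(p)>0$. The vectors $v$ for which $\hat v$ is tangent to $S$ form an affine space parallel to $T_pS_\mu$. Let $v(p)$ be the orthogonal projection of $U(p)$ to this space. The admissible vector $w$ of the induction hypothesis lies in the same space, so
$$|v-U|\le\eps\rho\qquad\text{and}\qquad|v-w|\le\eps\rho.$$
By \eqref{eq:grad}, $\hat v$ is therefore $(C\eps,\La+1)$-admissible for $\sS^*$. We enlarge $\eps$ and $\La$ accordingly.

The field $v$ is locally Lipschitz. Differentiating $\Pi(v-U)=0$ in a unit tangent direction $e$ of $S_\mu$ gives $\Pi D_ev=\Pi D_eU+O(\eps)$ almost everywhere on $S_\mu$. To find the normal part, write $\Psi_k=\partial_{z_k}\Psi$ and $v=\mu\partial_\mu\Psi+\sum_j v^j\Psi_j$. Then
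\begin{equation}\label{eq:dv}
\partial_{z_k}v=\hat v\Psi_k+\sum_j(\partial_{z_k}v^j)\Psi_j.
\end{equation}
As $\Psi_k=\Pi\Psi_k$, the normal part of \eqref{eq:dv} is $(\hat v\Pi)\Psi_k$, which is $o(1)$ by \eqref{rule2}. Thus
\begin{equation}\label{eq:Dv}
D_ev=\Pi D_eU+o(1).
\end{equation}
Since $\partial_{z_k}\log b=\ip{G_b}{\Psi_k}$, formula \eqref{eq:dv} also shows that $\la_b=\hat v\log b$ satisfies
$$\partial_{z_k}\la_b=\ip{\hat vG_b}{\Psi_k}+\ip{G_b}{\partial_{z_k}v}.$$
Admissibility gives $|\hat vG_b|\le\La|G_b|$, so by \eqref{eq:grad} and \eqref{eq:Dv}
\begin{equation}\label{eq:Dla}
|\nabla^S\la_b|\le C/\rho.
\end{equation}

\emph{Step 4: extension and gluing.} For $x\in\mathcal T$ let $\tilde\beta(x)$ be the value of \eqref{def:beta} at $s(x)$ for the vector $\hat v$ at $(\mu,\pi x)$, and set
$$\tilde U(x)=v(\pi x)+\tilde\beta(x)\,(x-\pi x).$$
As $1\in\sB$ and $s\le1$ we have $0\le\tilde\beta\le\La$. By \eqref{eq:grad} and \eqref{eq:Dla}, $\tilde\beta$ is locally Lipschitz with $s|\nabla\tilde\beta|\le\tau+Cs/\rho=o(1)$. With \eqref{eq:Dv} we find that almost everywhere
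$$D\tilde U=\Pi\,DU\,\Pi+\tilde\beta\,(\mathrm{id}-\Pi)+o(1),$$
where $\Pi$ and the tangential derivative of $U$ are evaluated at $\pi x$. So $D\tilde U=O(1)$, and its symmetric part is at least $-o(1)$. We also have $|\tilde U-U|\le C(s+\eps\rho)$.

Let $\chi$ equal $1$ where $s/\rho\le\eps^{1/2}$, equal $0$ where $s/\rho\ge\eps^{1/4}$, and be affine in $\log(s/\rho)$ in between. Then $|\nabla\chi|\,|\tilde U-U|\le C/|\log\eps|$. Define
$$U'=U+\chi\,(\tilde U-U)\ \text{ on }\mathcal T,\qquad U'=U\ \text{ on }D_R\setminus\mathcal T.$$
On $\{\rho>0\}$ the difference $U'-U$ is locally Lipschitz with gradient $O(1)$, and everywhere $|U'-U|\le C\eps^{1/4}\rho$. Hence $U'$ is $O(1)$-Lipschitz on $D_R$ and $|U'|=o(1)\mu^\theta$. It is $o(1)$-monotone because $DU'=(1-\chi)DU+\chi D\tilde U+o(1)$ almost everywhere.

It remains to check \eqref{eq:approx}. For this it suffices to find at each $q$ an admissible vector within $o(1)\min(\rho,s)$ of $U'(q)$. Where $s\ge\eps^{1/2}\rho$, the induction hypothesis gives $w$ with $|w-U(q)|\le\eps\rho\le\eps^{1/2}\min(\rho,s)$. On $\mathcal T$ we have $s\le\rho$, and Lemma \ref{lemma:transport} gives $\tilde w$ with $|\tilde w-\tilde U(q)|=o(1)s$. As admissibility is a convex condition, $(1-\chi)w+\chi\tilde w$ has the required properties.
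\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fields}]
We apply Lemma \ref{lemma:main} with $X=\R^{1+n}$, so that $\hat U$ is itself admissible at every point. For (a) we use a system that contains $f$ and $f/\mu$. If $f(x)=0$, then $Uf(x)=0$. Otherwise put $\kappa=U\log|f|\le\La$. The pair $(|f|/\mu,\kappa-1)$ is $o(1)$-balanced, so $\kappa\ge\frac12$ where $|f|\le\mu$.

For (b) we use the ball $D_2$ and a system that contains the bounded function $g(\mu,q)=f(\mu q)/\mu$, and set $V(x)=x+\mu U(x/\mu)$. At $x=\mu q$ we have $Vf=f+\mu\,\hat Ug$, and $\hat Ug=\la g$ with $\la\ge-o(1)$.
\end{proof}

\section{Estimates for connections on low energy regions}\label{sect:est}

We say that a Yang--Mills connection is \emph{$\delta$-small on $I$} if $\YM(\bA,[t-1,t+1])\le\delta^2$ for all $t\in I$. The $\eps$-regularity theorem \cite{Uh-rem,Nakajima} gives $\delta_0>0$ such that for $\delta\le\delta_0$ and $t\in I$
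\begin{equation}\label{eq:eps-reg}
\sup_{\{t\}\times Y}|\nabla_\bA^jF_\bA|\le C_j\,\YM(\bA,[t-1,t+1])^{1/2},\qquad j\ge0.
\end{equation}
After reducing $\delta_0$ we thus have $N\le1$ and $|\dot N|\le1$ on $I$. By Uhlenbeck's compactness theorem \cite{Uh-cpt} the classes $[A(t)]$ lie in a fixed $C^\infty$-compact set, on which $\bd$ induces the $C^\infty$ topology, and their distance from $\M$ tends to zero with $\delta$. Passing to temporal gauge shows that $\bd([A(a)],[A(b)])\le\int_a^b\norm E$.

We recall the local model near a flat connection $\Gamma$, see \cite{DK,MMR}. Fix $k>\frac12\dim Y+3$ and let $\K=\{u\in H^k:d_\Gamma^*u=0\}$. By the slice theorem, for small $\si$ the set
$$\mathcal U_\si(\Gamma)=\{[\Gamma+u]:u\in\K,\ \norm u_{H^k}<\si\}$$
is a neighbourhood of $[\Gamma]$, and $u$ is unique up to the stabiliser of $\Gamma$. As long as $[A(t)]\in\mathcal U_\si(\Gamma)$ we may assume that $A(t)=\Gamma+u(t)$ with $u(t)\in\K$. By solving an ordinary differential equation in the stabiliser we may also assume that $\phi(t)\perp\ker d_\Gamma$. In these local considerations constants may depend on $\Gamma$ but not on $\si$.

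Since $d_A^*E=0$ and $d_\Gamma^*\dot u=0$, we have $\norm{d_A\phi}^2=\ip{\dot u}{d_A\phi}=\ip{\dot u}{[u,\phi]}$. The Poincar\'e inequality gives $\norm\phi_{H^1}\le C\si\norm{\dot u}$. Setting $\E(u)=\frac12\norm{F_{\Gamma+u}}^2$, we see from \eqref{eq:YM} that the momentum $p=E$ satisfies, for all $\xi\in\K$,
\begin{equation}\label{eq:momentum}
\norm{p-\dot u}\le C\si\norm{\dot u},\qquad|\ip{\dot p}\xi-d\E(u)\xi|\le C\norm\xi_{C^1}\norm{\dot u}^2.
\end{equation}

Let $Q=d^2\E(0)$ and let $\mathcal H\subset\K$ be its finite dimensional kernel, with the $L^2$ inner product. We split elements of the $L^2$-orthogonal complement $\mathcal H^\perp\subset\K$ as $y=y_++y_-$ according to the positive and negative spectrum, so that
$$Q(y_+)-Q(y_-)\ge c\norm y_{H^1}^2.$$
At a flat connection $y_-=0$; we include this component for use in Section \ref{sect:general}.

The analytic implicit function theorem gives an analytic map $\Phi(x)=x+\psi(x)$, defined near a closed ball $\overline D\subset\mathcal H$, with $\psi(x)\in\mathcal H^\perp$, $\psi(0)=0$, $D\psi(0)=0$ and $d\E(\Phi(x))|_{\mathcal H^\perp}=0$. We set $f=\E\circ\Phi$ and write $u=\Phi(x)+y$ with $y\in\mathcal H^\perp$. Differentiating the defining identity gives $d^2\E(\Phi(x))(D\Phi(x)\xi,y)=0$. Moreover
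$$|d^3\E(u)(\xi_1,\xi_2,\xi_3)|\le C\norm{\xi_1}_{C^1}\norm{\xi_2}_{H^1}\norm{\xi_3}_{H^1}.$$
For $\norm u_{H^k}\le\si$, $y'\in\mathcal H^\perp$ and $\xi\in\mathcal H$, Taylor's formula therefore yields
\begin{align}
\E(u)&=f(x)+\tfrac12Q(y)+O(\si\norm y_{H^1}^2),\label{T1}\\
d\E(u)y'&=Q(y,y')+O(\si\norm y_{H^1}\norm{y'}_{H^1}),\label{T2}\\
d\E(u)D\Phi(x)\xi&=df(x)\xi+O(|\xi|\norm y_{H^1}^2).\label{T3}
\end{align}
In the Yang--Mills case $f\ge0$, and for small $\si$
\begin{equation}\label{eq:coercive}
f(x)+c\norm y_{H^1}^2\le\E(u)=\tfrac12\norm B^2.
\end{equation}
So the flat connections near $\Gamma$ are parametrised by $Z=f^{-1}(0)$.

\begin{lemma}[Virial identities]\label{lemma:virial}
Let $u(t)$ and $p(t)$ be $C^1$ curves that satisfy $\norm u_{H^k}\le\si$ and \eqref{eq:momentum}, and put $\cN^2=\norm{\dot u}^2+\norm y_{H^1}^2$. Let $X$ be a $\La$-Lipschitz vector field with $|X|\le\si$ on a ball that contains the curve $x(t)$. Then for almost every $t$
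\begin{align*}
\tfrac d{dt}\ip p{D\Phi(x)X(x)}&=\ip{\dot x}{\tfrac d{dt}X(x)}+Xf(x)+O(\si\cN^2),\\
\tfrac d{dt}\ip p{y_+}&=\norm{\dot y_+}^2+Q(y_+)+O(\si\cN^2),
\end{align*}
with constants that depend on $\La$ but not on $\si$.
\end{lemma}

\begin{proof}
As $D\psi(x)=O(\si)$, we have $p=\dot x+\dot y_++\dot y_-+O(\si\norm{\dot u})$, and the three main terms are orthogonal. As $|X|\le\si$, we also have $\frac d{dt}(D\Phi(x)X(x))=\frac d{dt}X(x)+O(\si\norm{\dot u})$. This accounts for the terms in which the derivative does not fall on $p$. The remaining terms are given by \eqref{eq:momentum} combined with \eqref{T3} and \eqref{T2}, since both $D\Phi(x)X(x)$ and $y_+$ are $O(\si)$ in $C^1$.
\end{proof}

The next estimate takes the place of exponential decay. It holds on intervals of any length and allows the curve to travel arbitrarily far along $\M$.

\begin{prop}\label{prop:key}
For every $\eta>0$ there are $\delta>0$, $\theta\in(0,1]$ and $C$ such that every Yang--Mills connection that is $\delta$-small on $J=[a,b]$ satisfies
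\begin{equation}\label{eq:key}
\int_J\norm B^2\le\eta\int_JN^2+C\big(\sup_JN\big)^{\theta}\big(N(a)+N(b)\big).
\end{equation}
\end{prop}

\begin{proof}
Put $\mu=\sup_JN^2\le C\delta^2$, which we may assume to be positive. First let $\Gamma$ be flat and let $J'=[a',b']\subset J$ be an interval on which $[A(t)]\in\mathcal U_\si(\Gamma)$. If $\delta$ is small in terms of $\Gamma$ and $\si$, Proposition \ref{prop:fields}(a) gives a $\si$-monotone field $U$ with $|U|\le\mu^\theta\le\si$. By \eqref{eq:coercive} we have $f(x)\le\mu$ and $\norm y\le C\mu^{1/2}$ on $J'$. So
$$\V=\ip E{D\Phi(x)U(x)+y}$$
satisfies $|\V|\le C\mu^\theta\norm E$. Lemma \ref{lemma:virial} and \eqref{T1} give, for small $\si$,
$$\dot\V\ge\tfrac12f(x)+Q(y)-C\si\cN^2\ge\tfrac14\norm B^2-C\si\norm E^2.$$
We fix $\si=\si(\Gamma,\eta)$ so small that integration yields
\begin{equation}\label{eq:local}
\int_{J'}\norm B^2\le\frac\eta2\int_{J'}\norm E^2+C\mu^\theta\big(\norm{E(a')}+\norm{E(b')}\big).
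\end{equation}
Finitely many of these neighbourhoods cover $\M$. By Lebesgue's covering lemma we find $r_0,\delta,\theta>0$ and $C$ such that \eqref{eq:local} holds for every $J'\subset J$ with $\int_{J'}\norm E\le4r_0$.

If $\int_J\norm E\le4r_0$ we are done. Otherwise divide $J$ into consecutive intervals $J_1,\dots,J_l$ with $r_0\le\int_{J_j}\norm E\le2r_0$, and let $t_j$ minimise $\norm E$ on $J_j$. Then $r_0\norm{E(t_j)}\le\int_{J_j}\norm E^2$. We add the estimates \eqref{eq:local} for the intervals between consecutive points of $a,t_1,\dots,t_l,b$. The interior boundary terms contribute at most $2C\mu^\theta r_0^{-1}\int_J\norm E^2$, which is at most $\frac\eta2\int_J\norm E^2$ once $\delta$ is small.
\end{proof}

To turn this into a bound on length we use an elementary lemma.

\begin{lemma}\label{lemma:ode}
Let $N:I\to[0,1]$ be $1$-Lipschitz, let $h\ge0$ and $\theta\in(0,1]$, and write $e(J)=\int_JN^2$. Suppose that every $J=[a,b]\subset I$ with $e(J)>h|J|$ satisfies
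\begin{equation}\label{eq:hyp}
e(J)\le C_0\big(\sup_JN\big)^\theta\big(N(a)+N(b)\big).
\end{equation}
\begin{enumerate}
\item[(a)] If $I$ is compact, there is an interval $J\subset I$, possibly a point, with $e(J)\le h|J|$ and $\int_{I\setminus J}N\le C(\sup_IN)^{\theta/3}$, where $C=C(C_0,\theta)$.
\item[(b)] If $I=[t_0,\infty)$, $h=0$ and $N(t)\to0$, then $e([t,\infty))=O(t^{-1-2\nu})$ for some $\nu=\nu(\theta)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ satisfy \eqref{eq:hyp}, and put $e=e(J)$, $n=N(a)+N(b)$ and $\alpha=\theta/3$. Then $e\le2C_0\sup_IN$, and we claim that
\begin{equation}\label{eq:loj}
n\ge c\,e^{1-\alpha}.
\end{equation}
If $n^3\ge e$ this is clear, as $e$ is bounded. Otherwise $\sup_JN^3\le n^3+3e\le4e$, and \eqref{eq:hyp} gives \eqref{eq:loj}.

For (a) write $I=[a,b]$ and $J_r=[a+r,b-r]$. Let $r_*$ be the least $r\ge0$ with $e(J_r)\le h|J_r|$. It exists because $J_r$ eventually shrinks to a point. For $r<r_*$ we have $-\frac d{dr}e(J_r)\ge\frac12n^2$, so \eqref{eq:loj} gives $-\frac d{dr}e(J_r)^\alpha\ge cn$. Integration over $[0,r_*]$ proves (a) with $J=J_{r_*}$.

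For (b) let $b\to\infty$ in \eqref{eq:loj}. We see that $e(t)=e([t,\infty))$ is finite and satisfies $-\dot e=N^2\ge ce^{2-2\alpha}$. Hence $e(t)=O(t^{-1/(1-2\alpha)})$.
\end{proof}

\begin{cor}\label{cor:split}
For every $\eta\in(0,1)$ there is $\delta>0$ with the following property. If $\bA$ is $\delta$-small on a compact interval $I$, then there is an interval $J\subset I$ with
\begin{equation}\label{eq:split}
\int_{I\setminus J}N\le\eta\qquad\text{and}\qquad\int_JN^2\le(1+\eta)H^+|J|.
\end{equation}
In particular
\begin{equation}\label{eq:length}
\sqrt{H^+}\,|I|\le\int_I\norm E\le\eta+(1+\eta)\sqrt{H^+}\,|I|.
\end{equation}
\end{cor}

\begin{proof}
We have $e(J)=H|J|+2\int_J\norm B^2$ for every interval $J$. So $e(J)>(1+\eta)H^+|J|$ implies $\int_J\norm B^2\ge\frac\eta4e(J)$, and then Proposition \ref{prop:key}, applied with $\eta/8$, gives \eqref{eq:hyp}. Lemma \ref{lemma:ode}(a) with $h=(1+\eta)H^+$ now yields \eqref{eq:split} once $\delta$ is small. The bounds \eqref{eq:length} follow from $H\le\norm E^2\le N^2$ and the Cauchy--Schwarz inequality.
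\end{proof}

Finally we need to know that the Coulomb gauge almost realises the distance.

\begin{lemma}\label{lemma:dist}
If $u\in\K$ and $\norm u_{H^k}\le\si$, then $\bd([\Gamma+u],[\Gamma])\ge(1-C\si)\norm u$.
\end{lemma}

\begin{proof}
We view a gauge transformation $g$ as an orthogonal endomorphism of the associated vector bundle, so that $\norm{g^*(\Gamma+u)-\Gamma}=\norm{d_\Gamma g+ug}$. We may assume that this is at most $\norm u$, so $\norm{d_\Gamma g}\le2\norm u$. Then $g=g_0+g_1$ with $d_\Gamma g_0=0$ and $\norm{g_1}\le C\norm u$. The form $ug_0$ is coclosed and hence orthogonal to $d_\Gamma g$. Therefore
$$\norm{d_\Gamma g+ug}\ge\norm{ug_0}-\norm{ug_1}\ge\norm u-2\norm{ug_1}\ge(1-C\si)\norm u.\qedhere$$
\end{proof}

\section{Proof of Theorems \ref{thm:end} and \ref{thm:neck}}\label{sect:proof}

\begin{proof}[Proof of Theorem \ref{thm:end}]
As $|H|\le N^2$ and the energy is finite, we have $H=0$ and so $N^2=2\norm B^2$. For any $\delta>0$ the connection is $\delta$-small on some interval $[t_0,\infty)$, and $N(t)\to0$ by \eqref{eq:eps-reg}. Proposition \ref{prop:key} with $\eta=\frac14$ gives \eqref{eq:hyp}, so Lemma \ref{lemma:ode}(b) gives the claimed decay of the energy. Using \eqref{eq:eps-reg} and the Cauchy--Schwarz inequality on dyadic intervals we deduce that
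$$\int_t^\infty\sup_Y|\nabla_A^jE|\le C_jt^{-\nu}\qquad\text{for all }j.$$
In temporal gauge $\dot A=E$. By induction on $j$, $A(t)$ therefore converges in $C^j$ at the rate $t^{-\nu}$. The limit is flat since $B\to0$.
\end{proof}

Before we turn to the necks we complete the definition of stratified geodesics. Fix a finite cover of $\M$ by sets $\mathcal U_\si(\Gamma)$ that are small enough for the local description of Section \ref{sect:est}. For each of them define a smooth Riemannian metric on the ball $D\subset\mathcal H$, which we may take to be small, by
\begin{equation}\label{def:metric}
\mathsf g_x(\xi)=\min\big\{\norm{D\Phi(x)\xi-d_{\Gamma+\Phi(x)}\phi}^2:\phi\in H^1,\ \phi\perp\ker d_\Gamma\big\}.
\end{equation}

\begin{lemma}\label{lemma:strat}
The set $Z=f^{-1}(0)\cap D$ has a finite stratification with the following property. Every smooth, compactly supported tangent vector field on a stratum extends to a Lipschitz vector field $X$ on $D$ with $|Xf|\le C|f|$.
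\end{lemma}

\begin{proof}
If $f\equiv0$ we take the single stratum $D$. In general we use the following theorem of Parusi\'nski \cite{Par}, see also \cite{NV}. A compact subanalytic set has a finite stratification, compatible with given subanalytic subsets, such that every Lipschitz vector field on a skeleton that is tangent to the strata extends to such a field on the whole set.

We apply this to the union of $\overline D\times\{0\}$ and the graph of $f$, compatibly with these two sets and with $Z\times\{0\}$. A given field on a stratum in $Z\times\{0\}$ is extended by zero to the corresponding skeleton, and then to a Lipschitz field $(X_1,X_2)$ with values in $\mathcal H\times\R$. Tangency gives $X_2(x,0)=0$ and $X_2(x,f(x))=df(x)X_1(x,f(x))$. So $X(x)=X_1(x,f(x))$ satisfies
$$|Xf(x)|=|X_2(x,f(x))-X_2(x,0)|\le C|f(x)|.\qedhere$$
\end{proof}

These are the stratifications referred to in the introduction. In any time interval, a continuous curve in $Z$ stays in a single stratum near each time at which the dimension of its stratum is maximal. This is why the geodesic equation holds on an open and dense set.

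\begin{proof}[Proof of Theorem \ref{thm:neck}]
We pass to subsequences without further mention. Note that $2T_i|H_i|$ is bounded by the energy, so $H_i\to0$.

\emph{Step 1: the necks, their energy and their length.} Let $\delta_1$ be given by Proposition \ref{prop:key} for $\eta=\frac14$. On intervals on which $\bA_i$ is $\delta_1$-small we then have
\begin{equation}\label{eq:gap}
\YM(\bA_i,[a,b])\le2H_i(b-a)+C\big(N_i(a)+N_i(b)\big).
\end{equation}
The set of $t$ with $|t|\ge T_i-1$ or $\YM(\bA_i,[t-1,t+1])>\delta_1^2$ is covered by a bounded number of unit intervals. It therefore lies within bounded distance of finitely many of its points $-T_i=t_i^0<\dots<t_i^{\bar m}=T_i$, whose mutual distances tend to infinity. We fix $m$, and may assume that the limit $L$ exists.

For large $R$ and $t\in I_i(R)$ we can choose $a\in[t-R/2,t-1]$ and $b\in[t+1,t+R/2]$ at which $N_i^2\le C/R$. So \eqref{eq:gap} gives
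\begin{equation}\label{eq:small}
\lim_{R\to\infty}\limsup_{i\to\infty}\sup_{t\in I_i(R)}\YM(\bA_i,[t-1,t+1])=0.
\end{equation}
For every $\eta$, Proposition \ref{prop:key} and Corollary \ref{cor:split} thus apply on all subintervals of $I_i(R)$ once $R$ and $i$ are large. As the energy is bounded and $\eta$ is arbitrary, \eqref{eq:key} shows that $\lim_R\limsup_i\int_{I_i(R)}\norm{B_i}^2=0$. Since $N_i^2=H_i+2\norm{B_i}^2$, this proves \eqref{eq:energy-id}.

By the Arzel\`a--Ascoli theorem we may assume that $[A_i(t_i^{m-1}+R)]$ converges for every large $R$. Applying \eqref{eq:length} on $[t_i^{m-1}+R,t_i^{m-1}+R']$ and using $H_i\to0$, we see that these limits converge as $R\to\infty$. Their limit $\Gamma^-$ is flat by \eqref{eq:small}. The same argument gives $\Gamma^+$. If $L=0$, then claim (1) follows from \eqref{eq:length}.

From now on let $L>0$, so that $H_i>0$. We use the variable $s=\sqrt{H_i}\,(t-t_i^{m-1})$, denote derivatives in $s$ by a prime, and put $\tilde E_i=E_i/\sqrt{H_i}$ and $\tilde\phi_i=\phi_i/\sqrt{H_i}$. Let $K\subset(0,L)$ be a compact interval. Apply Corollary \ref{cor:split} on the interval $I$ that corresponds to a slightly larger compact interval in $(0,L)$. As $N_i\ge\sqrt{H_i}$, the set $I\setminus J$ has measure at most $\eta$ in the variable $s$. As $J$ is an interval, it contains $K$ for small $\eta$. Letting $\eta\to0$ in \eqref{eq:split} we conclude that
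\begin{equation}\label{eq:L1}
\norm{\tilde E_i}^2-1=H_i^{-1}\norm{B_i}^2\to0\qquad\text{in }L^1(K).
\end{equation}
Hence the curves $\gamma_i$ converge locally uniformly to a $1$-Lipschitz curve $\gamma:(0,L)\to\M$. By \eqref{eq:length} we have $\gamma(s)\to\Gamma^-$ as $s\to0$ and, if $L<\infty$, $\gamma(s)\to\Gamma^+$ as $s\to L$. The second curve in (3) is treated by reversing $t$. It remains to show that $\gamma$ is a stratified geodesic.

\emph{Step 2: no length is lost in the limit.} Fix $s_0\in(0,L)$ and let $\Gamma$ represent $\gamma(s_0)$. Let $\si$ be small, and then let $\mu$ be small in terms of $\si$. For large $i$ the curve $\gamma_i$ stays in $\mathcal U_\si(\Gamma)$ for $|s-s_0|\le\mu$. In the gauge of Section \ref{sect:est} we have $u_i(s_0)\to0$, so \eqref{eq:L1} and \eqref{eq:momentum} give
\begin{equation}\label{eq:upper}
|x_i(s)|\le\norm{u_i(s)}\le(1+C\si)\mu\qquad\text{for }|s-s_0|\le\mu.
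\end{equation}
Take $V$ from Proposition \ref{prop:fields}(b) with $\eps=\si$, and set
$$\V_i=\ip{\tilde E_i}{D\Phi(x_i)V(x_i)+y_i}.$$
Since $Vf\ge0$, Lemma \ref{lemma:virial} gives
$$\V_i'\ge(1-C\si)\norm{\tilde E_i}^2\ge1-C\si.$$
On the other hand $D\Phi(x_i)V(x_i)+y_i=u_i+O(\si\mu)$, so that
$$\V_i=\tfrac12(\norm{u_i}^2)'+O(\si\mu\norm{\tilde E_i}).$$
We integrate the inequality $\V_i(s_0+r)-\V_i(s_0-r)\ge2(1-C\si)r$ over $0<r<\mu$ and obtain, for large $i$,
$$\tfrac12\norm{u_i(s_0+\mu)}^2+\tfrac12\norm{u_i(s_0-\mu)}^2\ge(1-C\si)\mu^2.$$
In view of \eqref{eq:upper}, each of the two norms is at least $(1-C\si)\mu$. Lemma \ref{lemma:dist} now gives
$$\bd(\gamma(s_0\pm\mu),\gamma(s_0))\ge(1-C\si)\mu$$
for all small $\mu$. As $\si$ is arbitrary, $\gamma$ has metric speed one at $s_0$. So $\gamma$ is parametrised by arclength.

\emph{Step 3: the geodesic equation.} Let $K$ be a compact interval on which $\gamma$ stays in one of the fixed charts, and use the gauge of that chart. By \eqref{eq:L1}, \eqref{eq:momentum} and \eqref{eq:coercive}, the $u_i$ converge weakly in $H^1(K;L^2)$ to a limit $u=\Phi(x)$ with $x\in H^1(K;Z)$. By interpolation they also converge uniformly with values in $C^1(Y)$. Moreover $\tilde\phi_i\rightharpoonup\phi$ in $L^2(K;H^1)$. With $A=\Gamma+u$ it follows that
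$$\tilde E_i\rightharpoonup\tilde E:=u'-d_A\phi\quad\text{in }L^2(K\times Y),\qquad d_A^*\tilde E=0.$$
So $\phi$ is the minimiser in \eqref{def:metric}, and $\norm{\tilde E}^2=\mathsf g_x(x')$.

Applying the gauge transformation $\exp(-r\varphi)$ to $A(s+r)$, for smooth $\varphi$, shows that the metric speed of $\gamma$ is at most $\inf_\varphi\norm{u'-d_A\varphi}=\norm{\tilde E}$ almost everywhere. Thus $\norm{\tilde E}\ge1$ by Step 2. Together with \eqref{eq:L1} this shows that $\tilde E_i\to\tilde E$ \emph{strongly} in $L^2(K\times Y)$ and that $\mathsf g_x(x')=1$.

Let $X$ be a Lipschitz vector field on $D$ with $|Xf|\le Cf$, and let $\chi$ be a smooth function with compact support in the interior of $K$. We test \eqref{eq:YM} with $\Xi_i=\chi\,D\Phi(x_i)X(x_i)$. By \eqref{T3}, \eqref{eq:coercive} and \eqref{eq:L1},
$$\Big|\int_K\ip{\tilde E_i}{\Xi_i'+[\tilde\phi_i,\Xi_i]}\,ds\Big|=\frac1{H_i}\Big|\int_Kd\E(u_i)\Xi_i\,ds\Big|\le\frac C{H_i}\int_K\norm{B_i}^2\,ds\to0.$$
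On the left the first factor converges strongly and the second weakly. So $\Xi=\chi\,D\Phi(x)X(x)$ satisfies
\begin{equation}\label{eq:stationary}
\int_K\ip{\tilde E}{\Xi'+[\phi,\Xi]}\,ds=0.
\end{equation}
Since $\phi$ is the minimiser in \eqref{def:metric}, the left hand side of \eqref{eq:stationary} is the first variation of $\frac12\int_K\mathsf g_x(x')\,ds$ in the direction $\chi X(x)$. On an interval on which $x$ stays in one stratum, Lemma \ref{lemma:strat} allows us to use any smooth, compactly supported tangent field of that stratum. There $x$ is thus a weak, and hence smooth, solution of the geodesic equation of the stratum.
\end{proof}

We note that \eqref{eq:stationary} also holds across the times at which $x$ changes stratum, so the proof gives somewhat more than the theorem states.

\section{Other analytic functionals on cylindrical ends}\label{sect:general}

The proof of Theorem \ref{thm:general} needs no gauge fixing and only a single chart. On the other hand, $f$ can now change sign and the Hessian can have negative directions. We deal with both by using the conserved quantity.

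\begin{proof}[Proof of Theorem \ref{thm:general}]
By interpolation all derivatives of $\dot u$ tend to zero as $t\to\infty$. So there are $t_j\to\infty$ for which $u(t_j)$ converges smoothly to a critical point $u_\infty$ that does not depend on $t$. By elliptic regularity $u_\infty$ is analytic. We use the exponential map to write maps near $u_\infty$ as sections of $u_\infty^*TM$, again denoted by $u$. This preserves the assumptions on $F$. We equip this bundle with the metric $F_{\dot u\dot u}(\cdot,0,0,0)$, which is positive definite by the Legendre--Hadamard condition.

Let $\K=H^k$ and $\E(u)=\int_YF(\cdot,u,\nabla u,0)$, where we add a constant to $F$ so that $\E(0)=0$. The Hessian $Q$ is strongly elliptic. So the analytic reduction of Section \ref{sect:est} applies, as in \cite{Simon}, and so do \eqref{T1}--\eqref{T3}.

Fix a small $\si$ and consider large times at which $\norm u_{H^k}\le\si$. Since $F$ is even in $\dot u$, the Euler--Lagrange equation shows that $p=F_{\dot u}$ satisfies \eqref{eq:momentum}. Hence Lemma \ref{lemma:virial} applies. By \eqref{T2} we have $\norm y_{H^1}^2\le C\,d\E(u)(y_+-y_-)$. As $\dot p\to0$, it follows that $\cN\to0$ as $t\to\infty$ through such times. The Lipschitz constant of $\cN$ tends to zero as well.

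The Hamiltonian $\int_Y(F_{\dot u}\cdot\dot u-F)$ does not depend on $t$, and evaluating it at the times $t_j$ shows that it vanishes. Thus $\E(u)=(\frac12+O(\si))\norm{\dot u}^2$. By \eqref{T1} we obtain $|f(x)|\le C_1\cN^2$ and
$$f(x)+Q(y_+)=\tfrac12\big(\norm{\dot u}^2+Q(y_+)-Q(y_-)\big)+O(\si\cN^2)\ge c\,\cN^2.$$
Let $J=[a,b]$, with $a$ large, be an interval on which $\norm u_{H^k}\le\si$ and $\cN\not\equiv0$. Take $U$ from Proposition \ref{prop:fields}(a) for $\eps=\si$ and $\mu=C_1\sup_J\cN^2$, and set
$$\V=\ip p{D\Phi(x)U(x)+\La y_+}.$$
Since $\frac12\le\kappa\le\La$, Lemma \ref{lemma:virial} gives, for small $\si$,
$$\dot\V\ge\kappa\big(f(x)+Q(y_+)\big)-C\si\cN^2\ge\tfrac c4\,\cN^2.$$
Also $|\V|\le C\mu^\theta\cN$. So $\cN$ satisfies the hypothesis of Lemma \ref{lemma:ode} with $h=0$.

Part (a) of that lemma shows that, on any interval $[t_j,b]$ on which $\norm u_{H^k}\le\si$, the length $\int\norm{\dot u}$ is bounded by a quantity that does not depend on $b$ and tends to zero as $j\to\infty$. By interpolation we get $\norm u_{H^k}\le\si/2$ on this interval once $j$ is large. Therefore $\norm{u(t)}_{H^k}<\si$ for all $t\ge t_j$. Part (b) and the Cauchy--Schwarz inequality on dyadic intervals now give $\int_t^\infty\norm{\dot u}\le Ct^{-\nu}$. So $u(t)$ converges to $u_\infty$ at a polynomial rate in $L^2$, and by interpolation in every $C^j$.
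\end{proof}

\end{document}
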